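\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ev}{\mathrm{ev}}

\title{Small Differential Equations\\ and the Hyperbolicity of General Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A projective variety is hyperbolic if every holomorphic map from $\CC$ to it is constant. Kobayashi conjectured that a general hypersurface of large degree $d$ in $\PP^n$ is hyperbolic, and that its complement is too. We prove both statements as soon as
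$$d\ \ge\ 120\,(n+1)^2(\log d)^2,$$
that is, from a degree of order $n^2\log^2 n$ on. The best previous bound known to us is of order $n^4$. The proof is short. It rests on a differential equation of very low degree, which is found by linear algebra.

The same method settles a conjecture of Kohn, Marchetti, Massarenti and Mella. For a general polynomial $\sigma$ of degree at least $R(k)$, the compositions $\sigma(p_1),\ldots,\sigma(p_k)$ are linearly independent for all distinct nonconstant polynomials $p_i$, whatever their degrees.

The optimal bound in Kobayashi's conjecture is expected to be linear in $n$. This remains open.
\end{abstract}

\section{Introduction}

Let $F\in\CC[X_0,\ldots,X_n]$ be a form of degree $d$, and let $X_F\subset\PP^n$ be its zero set. By Brody's theorem~\cite{Brody}, $X_F$ is hyperbolic in the sense of Kobayashi exactly when it receives no nonconstant holomorphic map from $\CC$. Throughout the paper, ``general'' means ``in a nonempty Zariski open set'', and logarithms are natural. The following problem goes back to Kobayashi~\cite{Kob70}.

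\begin{question}\label{q:kob}
From which degree on are $X_F$ and $\PP^n\setminus X_F$ hyperbolic for a general $F$?
\end{question}

Every hypersurface of degree at most $2n-3$ contains a line, and the answer is expected to be about $2n$. The works of Clemens, Ein and Voisin~\cite{Clemens,Ein,Voisin} support this expectation: they exclude rational curves in that range, for $F$ outside a countable union of subvarieties.

Transcendental curves are much harder to exclude. That some finite degree suffices was shown by Siu~\cite{Siu} and Brotbek~\cite{Brotbek}, and for complements by Brotbek and Deng~\cite{BD}. Brotbek's proof is based on Wronskians, and it gives bounds of the form $n^{O(n)}$~\cite{Deng,Dem20}. B\'erczi and Kirwan~\cite{BK} obtained a bound of order $n^4$ for $X_F$, by combining non-reductive invariant theory with the methods of~\cite{DMR} and~\cite{RY}. As far as we know this is the current record. Cadorel~\cite{Cadorel} gave another proof of a polynomial bound, of order $n^7$. Even for single examples, the lowest degree that we know of is about $n^2/4$, due to Huynh~\cite{Huynh}.

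Our second problem concerns hypersurfaces with separated variables. Newman and Slater~\cite{NS} showed that large enough powers of $k$ pairwise non-proportional polynomials are linearly independent. Kohn, Marchetti, Massarenti and Mella~\cite[Conjecture~1.2]{KMMM} conjectured a positive answer to the following analogue.

\begin{question}\label{q:comp}
Let $\sigma$ be a general univariate polynomial whose degree is large in terms of $k$ alone. Are $\sigma(p_1),\ldots,\sigma(p_k)$ linearly independent for all pairwise distinct nonconstant polynomials $p_1,\ldots,p_k$?
\end{question}

Their motivation is the identifiability of deep neural networks with polynomial activation. They prove a version in which the degree of $\sigma$ also depends on the degrees of the $p_i$.

\subsection{Our results}

The first theorem is proved in Section~\ref{sec:hyp}.

\begin{theorem}\label{th:kob}
Let $n,d\ge2$ satisfy $d\ge120\,(n+1)^2(\log d)^2$. For a general form $F$ of degree $d$, the hypersurface $X_F\subset\PP^n$ is hyperbolic, and its complement is hyperbolic and hyperbolically embedded in $\PP^n$.
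\end{theorem}

The hypothesis holds for all $d\ge(480+o(1))\,n^2\log^2n$. So general hypersurfaces come within a factor $O(\log^2n)$ of the best known examples. We have not optimized the constant, and in small dimension special methods give far better bounds (see for instance~\cite{Paun}).

The second theorem is proved in Section~\ref{sec:comp}. It answers Question~\ref{q:comp} completely.

\begin{theorem}\label{th:comp}
Let $\KK$ be a field of characteristic zero and let $k\ge2$. There is a bound $R(k)=O(k^5\log^3k)$ such that, for every $r\ge R(k)$, some nonempty Zariski open set $U\subset\KK[X]_{\le r}$ has the following property. If $\sigma\in U$ and $p_1,\ldots,p_k$ are pairwise distinct nonconstant polynomials over $\KK$, in any number of variables, then
$$1,\ \sigma(p_1),\ \ldots,\ \sigma(p_k)$$
are linearly independent.
\end{theorem}

Note that one open set works for all degrees of the $p_i$. The conclusion is unaffected by adding a constant to $\sigma$, so it also holds for a general $\sigma$ with $\sigma(0)=0$.

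\subsection{Main tools}

The starting idea comes from the work of Garc\'ia-Marco, Koiran and Pecatte~\cite{GKP} on sums of affine powers. Their method has two steps.
\begin{enumerate}[(i)]
\item The Wronskian yields a differential equation of minimal order, but of large degree. If one allows a higher order, a dimension count yields an equation of much smaller degree~\cite[Proposition~2.6]{GKP}.
\item A small equation cannot balance large powers against one another, so it must hold for each of them separately~\cite[Proposition~4.1]{GKP}.
\end{enumerate}

We carry out nonlinear versions of both steps. In Section~\ref{sec:small} we go up to order $q\approx2n\log d$ and count dimensions. This gives a differential polynomial $Q$ that vanishes to order $s$ on all curves along which $F$ is constant, and whose degree $\mu$ is only $O(sn\log d)$.

We then look at the first nonzero derivative of $Q$ at a hypothetical curve $f$, differentiating with respect to both the curve and the coefficients of $F$. Its order is at most $\mu$, because $Q$ is a nonzero polynomial of that degree. Among the directions of differentiation, at least $s$ are transverse to the condition ``$F(f)$ is constant''. Each of these brings out a large power $f_i^d$, while every direction costs only $O(q)$ in degree. Comparing the two gives $sd=O(\mu q)$, which is the theorem.

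Several ingredients are borrowed. Varying $F$ along vector fields of low pole order is the method of Voisin~\cite{Voisin} and Siu~\cite{Siu}, developed in~\cite{Paun,Merker,Darondeau}. Lemma~\ref{lem:tangent} is a variant of these results, and a pole order linear in $q$ already appears in Darondeau's paper~\cite{Darondeau}. Siu also constructs jet differentials by counting dimensions. The averaging over a simplex in Proposition~\ref{prop:small} resembles that of Demailly~\cite{Dem11}, and auxiliary polynomials of high multiplicity are classical in Diophantine approximation.

The difference with Siu's strategy is that $Q$ lives on the ambient space and vanishes on all jets of $X_F$. Its multiplicity is therefore bounded at every point, and no exceptional subvariety of $X_F$ is left to deal with.

\subsection{Future work}

Theorem~\ref{th:kob} falls short of the linear bound expected in Question~\ref{q:kob}. Our bound is the product of two factors of order $n\log n$: the ratio $\mu/s$, and the cost of a tangent vector. Lowering the second factor would be a natural next step. The value of $R(k)$ is probably far from optimal as well. Finally, we give no efficient test for membership in the open sets of the two theorems.

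\section{Preliminaries}

All fields have characteristic zero.

\subsection{Jets}\label{sec:jets}

Fix $\nu$ variables $X_i$ and an order $q\ge1$. A \emph{jet} is a point $x=(x_{i,l})$, with $0\le l\le q$, of an affine space $J$ of dimension $\nu(q+1)$. We identify it with the tuple of series $x_i(\eps)=\sum_lx_{i,l}\eps^l$. The sign $\equiv$ denotes congruence modulo $\eps^{q+1}$. For a polynomial $F$ we write
$$F(x(\eps))\equiv F_0(x)+F_1(x)\eps+\cdots+F_q(x)\eps^q.$$

Let $S$ be a finite-dimensional space of polynomials, defined over $\QQ$. A jet $x$ is \emph{regular} if the map $G\mapsto G(x(\eps))$ sends $S$ onto the space of all series modulo $\eps^{q+1}$. This is an open condition. We define
$$Z=\{(F,x)\in S\times J:\ x\text{ is regular and }F_1(x)=\cdots=F_q(x)=0\}.$$
This set is a vector bundle over the set of regular jets. When nonempty, it is therefore smooth and irreducible.

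At a point $(F,x)$ of $Z$, the differential of the $q$ equations sends a vector $(G,\eta)\in S\times J$ to
\begin{equation}\label{eq:normal}
\mathcal N(G,\eta)=G(x(\eps))+\sum_i\frac{\partial F}{\partial X_i}(x(\eps))\,\eta_i(\eps),
\end{equation}
taken modulo $\eps^{q+1}$ and modulo its constant term. The tangent space of $Z$ is $T=\ker\mathcal N$. The map $\mathcal N$ identifies the quotient by $T$ with the span of $\eps,\ldots,\eps^q$.

We will use points with coordinates in a field of functions of one variable $t$. If $f(t)$ is a tuple of such functions, its jet is given by $x(\eps)\equiv f(t+\eps)$. If $F(f)$ is constant, this jet satisfies $F_1=\cdots=F_q=0$.

\subsection{Leading forms}

The \emph{order} of a polynomial at a point is the least order of a partial derivative that does not vanish there. We denote by $\partial_v$ the derivative along a constant vector $v$.

\begin{lemma}\label{lem:leading}
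Let $P$ be a point of a smooth subvariety $Z$ of an affine space, and let $\mathcal T$ be a spanning set of its tangent space $T$. Let $Q$ be a nonzero polynomial of order at least $s\ge1$ everywhere on $Z$, and of order $\kappa$ at $P$. Then there are an integer $j$ with $s\le j\le\kappa$ and vectors $t_1,\ldots,t_{\kappa-j}\in\mathcal T$ such that the multilinear form
$$\Theta(v_1,\ldots,v_j)=\partial_{t_1}\cdots\partial_{t_{\kappa-j}}\partial_{v_1}\cdots\partial_{v_j}Q(P)$$
is nonzero and depends only on the classes of the $v_i$ modulo $T$.
\end{lemma}

\begin{proof}
Let $\Phi(v_1,\ldots,v_\kappa)=\partial_{v_1}\cdots\partial_{v_\kappa}Q(P)$. Up to a factor $\kappa!$, this is the polarization of the lowest homogeneous part of $Q$ at $P$.

Take formal coordinates $(y,z)$ at $P$ in which $Z$ is given by $y=0$. Then $Q$ belongs to the ideal $(y)^s$, and so does its lowest homogeneous part. Hence $\Phi$ vanishes whenever more than $\kappa-s$ of its arguments lie in $T$.

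Let $j$ be the least integer such that $\Phi$ takes a nonzero value with $\kappa-j$ arguments in $T$. Then $j\ge s$. By multilinearity these arguments can be chosen in $\mathcal T$. By minimality of $j$, the resulting form $\Theta$ vanishes as soon as one of the $v_i$ lies in $T$.
\end{proof}

\subsection{Entire curves}

We use the following form of the theorems of Brody and Green~\cite{Brody,Green} (see also~\cite[Section~3.6]{Kob98}). Suppose that $X_F$ is not hyperbolic, or that its complement is not hyperbolically embedded. Then there is a nonconstant holomorphic map $g:\CC\to\PP^n$, with bounded Fubini--Study derivative, whose image either lies in $X_F$ or avoids $X_F$.

\begin{lemma}\label{lem:lift}
In this situation there are entire functions $f_0,\ldots,f_n$ of finite order, without common zero, such that $F(f)$ is constant and the map $(f_0:\cdots:f_n)$ is not rational.
\end{lemma}

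\begin{proof}
The map $g$ has order at most $2$. If it is rational, replace it by $g\circ\exp$, which has order $1$ and is not rational. Say that the coordinate $g_0$ is not identically zero. Let $f_0$ be a canonical product with the same zeros as $g_0$, and let $f_i=f_0\,g_i/g_0$. These functions are entire of finite order, and have no common zero.

Either $F(f)=0$, or $F(f)$ has no zero. In the second case $F(f)=\exp h$ for a polynomial $h$, and we multiply $f$ by $\exp(-h/d)$.
\end{proof}

\medskip
The next lemma is the only other analytic ingredient.

\begin{lemma}\label{lem:growth}
Let $f$ be as in Lemma~\ref{lem:lift}, let $\Psi\ne0$ be a meromorphic function, and let $A,B\ge0$ be integers. Suppose that for every $i$, the function $f_i^B\Psi$ is a homogeneous polynomial of degree $A$, with complex coefficients, in $f_0,\ldots,f_n$ and their derivatives. Then $B\le A$.
\end{lemma}

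\begin{proof}
Since the $f_i$ have no common zero, $\Psi$ is entire. Let $\|f\|=\max_i|f_i|$. Let $\Lambda$ be the maximum of $1$ and of the quotients $|f_i^{(l)}/f_i|$, over the $f_i\ne0$ and the finitely many orders $l$ that occur. For some constant $C$ we have
$$|\Psi|\,\|f\|^B\le C\,(\Lambda\|f\|)^A.$$
Take logarithms and average over the circle of radius $\rho\ge2$. The mean of $\log|\Psi|$ is bounded below, by Jensen's formula. The mean of $\log\Lambda$ is $O(\log\rho)$, by the lemma on the logarithmic derivative for functions of finite order~\cite{Hayman}. The mean of $\log\|f\|$ is the Cartan characteristic $T_f(\rho)$, up to a constant.

It follows that $(B-A)\,T_f(\rho)\le O(\log\rho)$. Only rational maps satisfy $T_f(\rho)=O(\log\rho)$, so $B\le A$.
\end{proof}

\section{A small differential equation}\label{sec:small}

In this section $S$ consists of polynomials of degree at most $d$ in $\nu\ge2$ variables $X_1,\ldots,X_\nu$. We set
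\begin{equation}\label{eq:q}
q=\lceil2\nu\log d\rceil,\qquad\text{and we assume that }d\ge2\text{ and }4q\le d.
\end{equation}
Let $\Gamma(F,x)=\frac{\partial F}{\partial X_1}(x(0))$. We also assume that $\Gamma$ is nonzero at some point of $Z$.

\begin{proposition}\label{prop:small}
There are integers $\mu,s\ge1$ with
$$\mu\le9\,\nu s\log d$$
and a nonzero polynomial $Q(F,x)$ on $S\times J$, with rational coefficients and of degree at most $\mu$ in $x$, which has order at least $s$ at every point of $Z$. If $S$ consists of forms of degree $d$, then $Q$ can be taken homogeneous of degree $\mu$ in $x$.
\end{proposition}

\begin{proof}
Let $F$ be the generic element of $S$. Give the variable $x_{i,l}$ the weight $l$, and call the $x_{i,0}$ the \emph{base variables}.

\medskip\noindent\emph{Change of variables.}
For $l\ge1$, the polynomial $F_l-\Gamma x_{1,l}$ does not involve $x_{1,l}$. It is homogeneous of weight $l$, and has degree at most $d-1$ in the base variables. Introduce new variables $y_l$ of weight $l$, and solve the equations $y_l=F_l$ successively for $x_{1,1},\ldots,x_{1,q}$. We claim that
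\begin{equation}\label{eq:elim}
x_{1,l}=P_l/\Gamma^{2l-1},
\end{equation}
where $P_l$ is a polynomial in the coefficients of $F$, the base variables, the $y$'s and the $x_{i,l'}$ with $i\ge2$. Moreover, $P_l$ has weight $l$, and degree at most $(2l-1)(d-1)$ in the base variables.

Indeed, consider a monomial of weight $l$ that does not involve $x_{1,l}$. Its factors $x_{1,l_1},\ldots,x_{1,l_p}$ with $l_i\ge1$ satisfy $\sum_i(2l_i-1)\le2l-2$. The claim follows by induction on $l$.

\medskip\noindent\emph{The unknowns.}
Let $\omega$ be an integer that tends to infinity, all other parameters being fixed. Put
$$N=\nu q,\qquad H=1+\frac12+\cdots+\frac1q,\qquad\lambda=\frac{H\omega}{q},\qquad s=\Big\lfloor\frac{\omega}{eN}\Big\rfloor.$$
Let $\mathcal A$ be the set of monomials of weight at most $\omega$ in the $N$ variables $x_{i,l}$ with $l\ge1$. Their exponents are the lattice points of a dilated simplex, so
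$$|\mathcal A|\sim\frac{\omega^N}{N!\,(q!)^\nu}.$$
The average exponent of $x_{i,l}$ over $\mathcal A$ is asymptotic to $\omega/((N+1)l)$. The average degree is thus asymptotic to $\nu H\omega/(N+1)$, which is less than $\lambda$. By Markov's inequality, for large $\omega$ at least half of the monomials of $\mathcal A$ have degree at most $2\lambda$.

We multiply these monomials by all monomials of degree at most $\lambda$ in the base variables, and we look for $Q$ in the span of the products. Then $Q$ has degree at most $\mu=\lfloor3\lambda\rfloor$, and the number of unknown coefficients is at least
$$\Big(\frac12-o(1)\Big)\,|\mathcal A|\,\frac{\lambda^\nu}{\nu!}.$$

\medskip\noindent\emph{The equations.}
Substitute~(\ref{eq:elim}) in $Q$ and multiply by $\Gamma^{2\omega}$. The result is a polynomial of weight at most $\omega$. Its degree in the base variables is at most $\lambda+2\omega(d-1)\le2d\omega$.

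We require that all its monomials of degree less than $s$ in the $y$'s have a zero coefficient. These conditions are linear in $Q$, over the field $\QQ(S)$ of rational functions on $S$. Count separately the factors in the $y$'s, in the $x_{i,l}$ with $i\ge2$ and $l\ge1$, and in the base variables. The number of conditions is at most
$$(1+o(1))\ \frac{s^q}{q!}\cdot\frac{\omega^{N-q}}{(N-q)!\,(q!)^{\nu-1}}\cdot\frac{(2d\omega)^\nu}{\nu!}.$$
Since $N!/(N-q)!\le N^q$, the ratio of equations to unknowns is at most
$$(2+o(1))\Big(\frac{Ns}{\omega}\Big)^q\Big(\frac{2dq}{H}\Big)^\nu\le(2+o(1))\,e^{-q}(2dq)^\nu\le(2+o(1))\,2^{-\nu},$$
where the last inequality comes from~(\ref{eq:q}). For large $\omega$ this ratio is less than $1$. So there is a nonzero solution $Q$, and we clear its denominators.

\medskip\noindent\emph{Conclusion.}
Substituting back $y_l=F_l$, we find that
\begin{equation}\label{eq:member}
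\Gamma^{2\omega}Q\in(F_1,\ldots,F_q)^s
\end{equation}
in the ring of polynomials on $S\times J$. Hence $Q$ has order at least $s$ at the points of $Z$ where $\Gamma\ne0$. These points are dense in the irreducible variety $Z$, so the same is true on all of $Z$.

The ratio $\mu/s$ tends to $3e\nu H$. We have $3e<9$ and $H\le1+\log q\le\log d$, which gives the required bound for large $\omega$.

Finally, if $S$ consists of forms, then $\Gamma$ and the $F_l$ are homogeneous in $x$. In that case~(\ref{eq:member}) holds for every homogeneous component of $Q$. We keep a nonzero one, and let $\mu$ be its degree.
\end{proof}

\medskip
Let $U\subset S$ be the set of those $F$ for which $Q(F,\cdot)$ is not the zero polynomial. It is a nonempty Zariski open set. Both applications use $Q$ through the following statement.

\begin{corollary}\label{cor:main}
Let $F\in U$. Let $x$ be a jet with coordinates in an extension field $\MM$, such that $(F,x)\in Z$. Let $\mathcal T$ span the tangent space of $Z$ at this point. Then there exist
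\begin{itemize}
\item integers $j,\kappa$ with $s\le j\le\kappa\le\mu$,
\item vectors $t_1,\ldots,t_{\kappa-j}\in\mathcal T$,
\item indices $l_1,\ldots,l_j\in\{1,\ldots,q\}$ and a nonzero $\theta\in\MM$,
\end{itemize}
with the following property. If $\xi\in\MM$ and $\mathcal N(v_i)=\xi\eps^{l_i}$ for $i=1,\ldots,j$, then
$$\partial_{t_1}\cdots\partial_{t_{\kappa-j}}\partial_{v_1}\cdots\partial_{v_j}Q(F,x)=\xi^j\theta.$$
\end{corollary}

\begin{proof}
The nonzero polynomial $Q(F,\cdot)$ has degree at most $\mu$, so its order at $x$ is at most $\mu$. The order $\kappa$ of $Q$ at $(F,x)$ is no larger. Lemma~\ref{lem:leading} now gives a nonzero multilinear form on the span of $\eps,\ldots,\eps^q$. Take for $\theta$ one of its nonzero values $\Theta(\eps^{l_1},\ldots,\eps^{l_j})$.
\end{proof}

\begin{remark}
The bound $\kappa\le\mu$ is the only place where the generality of $F$ is used. Some such hypothesis is needed, since Fermat surfaces of every degree contain lines.
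\end{remark}

\section{Hyperbolicity of general hypersurfaces}\label{sec:hyp}

In this section $S$ is the space of all forms of degree $d$ in $X_0,\ldots,X_n$. Thus $\nu=n+1$, and $X_0$ plays the role of the variable $X_1$ of Section~\ref{sec:small}. We take $q$ as in~(\ref{eq:q}). The hypothesis of Theorem~\ref{th:kob} implies that
\begin{equation}\label{eq:numbers}
4q\le d\qquad\text{and}\qquad6q+2\le13\,\nu\log d.
\end{equation}

\subsection{Interpolation on a jet}

Let $R_c$ be the space of homogeneous polynomials of degree $c$ in the variables $x_{i,l}$. Fix two distinct indices $a,b$ and put
$$W=x_{a,0}x_{b,1}-x_{b,0}x_{a,1},\qquad\Delta=x_{a,0}^q\,W^{2q}\in R_{5q}.$$
By a \emph{binary form} we mean a form of degree $q$ in $X_a$ and $X_b$.

\begin{lemma}\label{lem:interp}
Let $D\ge q$ and $0\le i\le n$, and let $h(\eps)$ have its coefficients in $R_c$. There is a binary form $B$ with coefficients in $R_{5q+c}$ such that the form $G=X_i^{D-q}B$ satisfies
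$$G(x(\eps))\equiv\Delta\,x_{i,0}^D\,h(\eps).$$
\end{lemma}

\begin{proof}
We first construct binary forms $B_0,\ldots,B_q$, with coefficients in $R_{4q}$, such that $B_l(x(\eps))\equiv\Delta\eps^l$. Let $L=x_{a,0}X_b-x_{b,0}X_a$, and substitute $\eps=x_{a,0}Wu$. Then
$$L(x(\eps))=x_{a,0}W^2u\,(1+\cdots),\qquad x_a(\eps)=x_{a,0}\,(1+\cdots),$$
where the dots stand for multiples of $u$ whose coefficients are polynomials in $x$. So for $0\le m\le q$, the binary form $W^{2(q-m)}L^mX_a^{q-m}$ takes the value $\Delta u^m(1+\cdots)$ at $x(\eps)$.

This system is triangular with unit diagonal. Hence, modulo $u^{q+1}$, each $\Delta u^l$ is the value of a binary form with polynomial coefficients. We multiply that form by $(x_{a,0}W)^l$ and keep the homogeneous part of degree $4q$ of its coefficients. This gives $B_l$.

Next, modulo $\eps^{q+1}$, the series
$$x_{i,0}^D\,x_i(\eps)^{-(D-q)}=x_{i,0}^q\Big(1+\sum_{l\ge1}\frac{x_{i,l}}{x_{i,0}}\,\eps^l\Big)^{-(D-q)}$$
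has its coefficients in $R_q$. Write its product with $h$ as $\sum_{l\le q}h_l\eps^l$, where $h_l\in R_{q+c}$. The form $B=\sum_lh_lB_l$ has the required property.
\end{proof}

\medskip
In particular, a jet with $\Delta\ne0$ is regular. The form $F=X_0^d$ and the jet $(1,\eps,0,\ldots,0)$ give a point of $Z$ where $\Gamma\ne0$. So Section~\ref{sec:small} applies.

\subsection{Tangent vectors of low cost}

Let $F$ have complex coefficients, and let $x$ be a jet over an extension $\MM$ of $\CC$. A vector $(G,\eta)$ \emph{has cost $c$} if the coefficients of $G$ are values at $x$ of elements of $R_c$, and those of $\eta$ are values at $x$ of elements of $R_{c+1}$.

Recall that $Q$ is homogeneous of degree $\mu$ in $x$. A derivative in one of the $x_{i,l}$ lowers this degree by one, and a derivative in a coefficient of $F$ preserves it. Therefore, if $v_1,\ldots,v_\kappa$ have costs $c_1,\ldots,c_\kappa$, then
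\begin{equation}\label{eq:cost}
\partial_{v_1}\cdots\partial_{v_\kappa}Q(F,x)\ \text{ is the value at $x$ of an element of }R_{\mu+c_1+\cdots+c_\kappa}.
\end{equation}

\begin{lemma}\label{lem:tangent}
If $(F,x)\in Z$ and $\Delta\ne0$ at $x$, then the tangent space $T$ of $Z$ at $(F,x)$ is spanned by vectors of cost at most $6q+1$.
\end{lemma}

\begin{proof}
We exhibit three families of tangent vectors.

\medskip\noindent\emph{Moving the jet.}
Fix $i$ and $l$. Let $\eta_i=\Delta x_{a,0}^{q+1}\eps^l$, and let the other components of $\eta$ be zero. Write $\partial F/\partial X_i=\sum_MF_M\,M$, where $M$ runs over the monomials of degree $q$ and the $F_M$ are forms of degree $d-1-q$ with complex coefficients.

Apply Lemma~\ref{lem:interp} with $D=q+1$, the index $a$, and $h=\eps^lM(x(\eps))$. It gives a form $G_M$ of degree $q+1$, with coefficients in $R_{6q}$, such that $G_M(x(\eps))\equiv\eta_i(\eps)M(x(\eps))$. By~(\ref{eq:normal}) the vector $(-\sum_MF_MG_M,\ \eta)$ is tangent. Its cost is $6q$.

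Modulo this family, every tangent vector is of the form $(G,0)$, where $G(x(\eps))$ is congruent to a constant.

\medskip\noindent\emph{Changing the constant.}
Lemma~\ref{lem:interp} with $D=d$, the index $a$ and $h=1$ gives such a vector, of cost $5q$, for which the constant is nonzero. It remains to span the space of the forms $G$ with $G(x(\eps))\equiv0$.

\medskip\noindent\emph{Forms that vanish on the jet.}
Let $M$ be a monomial of degree $D\in\{q,q+1\}$. Lemma~\ref{lem:interp} with $h=M(x(\eps))$ gives a binary form $B_M$ such that
$$\Delta\,x_{a,0}^D\,M-X_a^{D-q}B_M$$
vanishes on the jet. The coefficients of this form lie in $R_{5q+D}$. Its products by the monomials of degree $d-D$ therefore have cost at most $6q+1$.

Consider a monomial of degree $d$ in which the exponent of $X_a$ is less than $d-q$. The relations with $D=q+1$ rewrite it as a combination of monomials in which this exponent is larger. After repeating this step, we use the relations with $D=q$. We find that, modulo our family, every form of degree $d$ equals $X_a^{d-q}B$ for some binary form $B$.

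The forms $X_a^{d-q}B$ make up a space of dimension $q+1$. By Lemma~\ref{lem:interp}, evaluation at $x(\eps)$ is surjective on this space, hence injective. So our family spans all the forms that vanish on the jet.
\end{proof}

\subsection{Proof of Theorem~\ref{th:kob}}

Let $F\in U$, and suppose that one of the conclusions of the theorem fails. Take $f$ from Lemma~\ref{lem:lift}, and let $x$ be its jet, with coordinates in the field $\MM$ of meromorphic functions on $\CC$.

The map $(f_0:\cdots:f_n)$ is not constant, so we can choose $a,b$ with $W=f_af_b'-f_bf_a'\ne0$. Then $\Delta\ne0$. Since $F(f)$ is constant, $(F,x)$ is a point of $Z$. We apply Corollary~\ref{cor:main} to the spanning set of Lemma~\ref{lem:tangent}, and we put $\Psi=\Delta^j\theta\ne0$.

Fix $i\in\{0,\ldots,n\}$. For each $l$, Lemma~\ref{lem:interp} with $D=d$ and $h=\eps^l$ gives a vector $(G,0)$ of cost $5q$ such that
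$$\mathcal N(G,0)=\Delta f_i^d\,\eps^l.$$
We use these vectors as $v_1,\ldots,v_j$, with $\xi=\Delta f_i^d$. By~(\ref{eq:cost}), the function $\xi^j\theta=f_i^{dj}\Psi$ is a homogeneous polynomial in $f_0,\ldots,f_n$ and their derivatives. Its degree $A$ does not depend on $i$, and
$$A\le\mu+(6q+1)(\kappa-j)+5qj\le\mu+(6q+1)\kappa\le(6q+2)\,\mu.$$
Lemma~\ref{lem:growth} gives $dj\le A$. Since $j\ge s$, Proposition~\ref{prop:small} and~(\ref{eq:numbers}) yield
$$d\le(6q+2)\,\frac{\mu}{s}\le13\,\nu\log d\cdot9\,\nu\log d=117\,(n+1)^2(\log d)^2.$$
This contradicts the hypothesis on $d$. \hfill$\Box$

\section{Linear independence of compositions}\label{sec:comp}

We now prove Theorem~\ref{th:comp}. On a suitable line the $p_i$ remain distinct and nonconstant, so we may assume that they lie in $\KK[t]$. It suffices to exclude, for $\sigma$ in a nonempty open set, the relations
\begin{equation}\label{eq:relation}
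c_1\sigma(p_1)+\cdots+c_k\sigma(p_k)=c_0,\qquad c_0\in\KK,\quad c_1,\ldots,c_k\in\KK\setminus\{0\}.
\end{equation}
Indeed, the argument works for every $k\ge1$, and one can then intersect the open sets obtained for $1,\ldots,k$ terms.

\subsection{The setting}

The open set must not depend on the $c_i$, so we treat them as variables. We apply Section~\ref{sec:small} to the space
$$S=\Big\{\sum_{i=1}^kY_i\,\sigma(X_i):\ \deg\sigma\le r\Big\},\qquad\nu=2k,\qquad d=r+1,$$
which we identify with $\KK[X]_{\le r}$. The distinguished variable is $Y_1$. Let $q$ be as in~(\ref{eq:q}) and let $n_0=k(q+1)$. We assume that $r$ is large enough for $4q\le r+1$ and $n_0\le r$ to hold. A jet is now a tuple of series $(\gamma_i(\eps),x_i(\eps))$, which correspond to the variables $(Y_i,X_i)$.

Suppose that the $x_{i,0}$ are distinct and that the $x_{i,1}$ are nonzero. Consider the map
$$\ev:\ g\longmapsto\big(g(x_1(\eps)),\ldots,g(x_k(\eps))\big)\bmod\eps^{q+1}.$$
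Its kernel consists of the multiples of $\Pi=\prod_i(X-x_{i,0})^{q+1}$. So $\ev$ is an isomorphism on the polynomials of degree less than $n_0$, and the jet is regular if $\gamma_{1,0}\ne0$. Taking $\sigma=1$, $\gamma_i=1$ and $x_i=i+\eps$, we get a point of $Z$ where $\Gamma=1$. Corollary~\ref{cor:main} is therefore available.

Suppose now that some $\sigma\in U$ satisfies~(\ref{eq:relation}). The jet given by $\gamma_i=c_i$ and $x_i(\eps)\equiv p_i(t+\eps)$ then defines a point of $Z$ over $\MM=\KK(t)$.

Number the $p_i$ so that $p_1$ has the largest degree, and call this degree $m$. We say that an element of $\KK[t]$ has \emph{size} at most $c$ if its degree is at most $cm$. The size of a vector or of a polynomial in $X$ is the largest size of its coefficients. The jet has size at most $1$. Hence a derivative of $Q$ at our point, along vectors with coefficients in $\KK[t]$, has size at most $\mu$ plus the sum of their sizes.

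Let $\Delta\ne0$ be the determinant of $\ev$ on the polynomials of degree less than $n_0$, in the monomial bases. The entries of this matrix have size at most $n_0$, so $\Delta$ and the cofactors have size at most $n_0^2$. By Cramer's rule:
\begin{itemize}
\item[$(*)$] for every tuple of series $h$ of size at most $c$, there is a polynomial $g$ of degree less than $n_0$ and size at most $n_0^2+c$ such that $\ev(g)=\Delta h$.
\end{itemize}
We denote by $g_{i,l}$ the polynomial obtained when $h$ has $\eps^l$ in position $i$ and zeros elsewhere.

\subsection{Tangent vectors of small size}

Write a vector as $(\tau,\beta,\eta)$, where $\tau$, $\beta_i$ and $\eta_i$ are the variations of $\sigma$, $\gamma_i$ and $x_i$. Formula~(\ref{eq:normal}) becomes
$$\mathcal N(\tau,\beta,\eta)=\sum_{i=1}^k\Big(c_i\,\tau(x_i(\eps))+\beta_i(\eps)\,\sigma(x_i(\eps))+c_i\,\sigma'(x_i(\eps))\,\eta_i(\eps)\Big).$$

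\begin{lemma}\label{lem:tangent2}
The kernel of $\mathcal N$ is spanned by vectors of size at most $2n_0^2$.
\end{lemma}

\begin{proof}
The variation $\eta_i=\Delta\eps^l$ is compensated by $\tau=-g_{i,l}\,\sigma'$, and the variation $\beta_i=\Delta\eps^l$ is compensated by $\tau=-g_{i,l}\,\sigma/c_i$. These polynomials have size at most $n_0^2$, but their degree may be as large as $r+n_0-1$.

We bring the degree down to $r$ by performing the first steps of the Euclidean division by the monic polynomial $\Pi$. This does not change $\ev(\tau)$. Fewer than $n_0$ steps are needed, and each adds at most $n_0$ to the size. We obtain tangent vectors of size at most $2n_0^2$.

Modulo these vectors, a tangent vector has the form $(\tau,0,0)$. Write $\tau$ as a multiple of $\Pi$ plus a remainder $g$ of degree less than $n_0$. The multiples of $\Pi$ are spanned by the $X^a\Pi$, which have size at most $n_0$. The tuple $h=\ev(g)$ is subject to the sole condition that $\sum_ic_ih_i$ be congruent to a constant. This linear condition is defined over $\KK$, so its solutions are spanned by tuples of size $0$. We conclude with $(*)$.
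\end{proof}

\subsection{Proof of Theorem~\ref{th:comp}}

Apply Corollary~\ref{cor:main} to the spanning set of Lemma~\ref{lem:tangent2}. We make two choices of transverse vectors.

First, $\mathcal N(g_{1,l},0,0)=c_1\Delta\eps^l$. These vectors have coefficients in $\KK[t]$, so $\Psi=(c_1\Delta)^j\theta$ is a nonzero element of $\KK[t]$.

Second, let $r'=r-n_0$. Modulo $\eps^{q+1}$, the series $w(\eps)=p_1^{r'+q}\,x_1(\eps)^{-r'}$ has coefficients in $\KK[t]$ of size at most $q$. Apply $(*)$ with $\eps^lw(\eps)$ in position $1$ and zeros elsewhere. We get a polynomial $g$ of size at most $n_0^2+q$ such that $X^{r'}g$ has degree at most $r$ and
$$\mathcal N(X^{r'}g,0,0)=c_1\Delta\,p_1^{r'+q}\,\eps^l.$$
With these vectors, the derivative in Corollary~\ref{cor:main} equals $p_1^{(r'+q)j}\Psi$. Its degree in $t$ is at least $(r'+q)jm$, so
$$(r'+q)\,j\le\mu+2n_0^2\,(\kappa-j)+(n_0^2+q)\,j.$$
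Since $s\le j$ and $\kappa\le\mu$, this implies
$$r\le n_0+(2n_0^2+1)\,\frac{\mu}{s}\le n_0+18k\,(2n_0^2+1)\log(r+1).$$
We have $n_0=O(k^2\log r)$, so the right-hand side is $O(k^5\log^3r)$. The inequality therefore fails for all $r\ge R(k)$, where $R(k)=O(k^5\log^3(k+1))$. For such $r$, no $\sigma\in U$ satisfies a relation of the form~(\ref{eq:relation}). \hfill$\Box$

\begin{thebibliography}{00}

\bibitem{BK} G. B\'erczi and F. Kirwan. Non-reductive geometric invariant theory and hyperbolicity. {\em Invent. Math.} 235, 2024.

\bibitem{Brody} R. Brody. Compact manifolds and hyperbolicity. {\em Trans. Amer. Math. Soc.} 235, 1978.

\bibitem{Brotbek} D. Brotbek. On the hyperbolicity of general hypersurfaces. {\em Publ. Math. IH\'ES} 126, 2017.

\bibitem{BD} D. Brotbek and Y. Deng. Kobayashi hyperbolicity of the complements of general hypersurfaces of high degree. {\em Geom. Funct. Anal.} 29, 2019.

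\bibitem{Cadorel} B. Cadorel. Hyperbolicity of generic hypersurfaces of polynomial degree via Green--Griffiths jet differentials. Preprint, 2024.

\bibitem{Clemens} H. Clemens. Curves on generic hypersurfaces. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} 19, 1986.

\bibitem{Darondeau} L. Darondeau. Slanted vector fields for jet spaces. {\em Math. Z.} 282, 2016.

\bibitem{Dem11} J.-P. Demailly. Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture. {\em Pure Appl. Math. Q.} 7, 2011.

\bibitem{Dem20} J.-P. Demailly. Recent results on the Kobayashi and Green--Griffiths--Lang conjectures. {\em Jpn. J. Math.} 15, 2020.

\bibitem{Deng} Y. Deng. On the Diverio--Trapani conjecture. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} 53, 2020.

\bibitem{DMR} S. Diverio, J. Merker and E. Rousseau. Effective algebraic degeneracy. {\em Invent. Math.} 180, 2010.

\bibitem{Ein} L. Ein. Subvarieties of generic complete intersections. {\em Invent. Math.} 94, 1988.

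\bibitem{GKP} I. Garc\'ia-Marco, P. Koiran and T. Pecatte. Reconstruction algorithms for sums of affine powers. arXiv:1607.05420, 2016.

\bibitem{Green} M. Green. The hyperbolicity of the complement of $2n+1$ hyperplanes in general position in $\PP_n$, and related results. {\em Proc. Amer. Math. Soc.} 66, 1977.

\bibitem{Hayman} W. K. Hayman. {\em Meromorphic Functions.} Clarendon Press, 1964.

\bibitem{Huynh} D. T. Huynh. Construction of hyperbolic hypersurfaces of low degree in $\PP^n(\CC)$. {\em Internat. J. Math.} 27, 2016.

\bibitem{Kob70} S. Kobayashi. {\em Hyperbolic Manifolds and Holomorphic Mappings.} Marcel Dekker, 1970.

\bibitem{Kob98} S. Kobayashi. {\em Hyperbolic Complex Spaces.} Springer, 1998.

\bibitem{KMMM} K. Kohn, G. L. Marchetti, A. Massarenti and M. Mella. Linear independence of polynomial compositions and identifiability of deep neural networks. arXiv:2608.27113, 2026.

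\bibitem{Merker} J. Merker. Low pole order frames on vertical jets of the universal hypersurface. {\em Ann. Inst. Fourier} 59, 2009.

\bibitem{NS} D. J. Newman and M. Slater. Waring's problem for the ring of polynomials. {\em J. Number Theory} 11, 1979.

\bibitem{Paun} M. P\u{a}un. Vector fields on the total space of hypersurfaces in the projective space and hyperbolicity. {\em Math. Ann.} 340, 2008.

\bibitem{RY} E. Riedl and D. Yang. Applications of a Grassmannian technique to hyperbolicity, Chow equivalency, and Seshadri constants. {\em J. Algebraic Geom.} 31, 2022.

\bibitem{Siu} Y.-T. Siu. Hyperbolicity of generic high-degree hypersurfaces in complex projective space. {\em Invent. Math.} 202, 2015.

\bibitem{Voisin} C. Voisin. On a conjecture of Clemens on rational curves on hypersurfaces. {\em J. Differential Geom.} 44, 1996.

\end{thebibliography}
\end{document}
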